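\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{remark}[defi]{Remark}

\newcommand{\jap}[1]{\langle #1 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}

\title{Regularity and uniqueness of H-solutions to the Boltzmann equation with very soft potentials}
\author{Claude}
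\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the space-homogeneous Boltzmann equation for very soft inverse power laws, with initial data of finite entropy and finite moments. We prove that every H-solution satisfies the entropy identity and is smooth for positive times. It is moreover the only H-solution when the square root of the datum has subcritical Sobolev regularity, for instance when its Fisher information is finite. The proof rests on a dissipation estimate for the entropy lost under Gaussian smoothing. This is a finite-scale form of Tabary's estimate on the dissipation of the Fisher information, and it holds for solutions with no regularity.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

The velocity distribution $f_t=f_t(v)$ of a spatially homogeneous dilute gas obeys the Boltzmann equation
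\begin{equation}\label{eq:boltz}
\partial_t f_t(v)=\iint_{\Sp\times\R^3}\big(f_t(v')f_t(w')-f_t(v)f_t(w)\big)\,r^\gamma b(\sigma\cdot\sigma')\,d\sigma'dw .
\end{equation}
We describe a pair of velocities by the orthogonal coordinates
\begin{equation}\label{eq:coord}
z=\frac{v+w}{\sqrt2},\qquad y=\frac{v-w}{\sqrt2}=r\sigma,\qquad r\geq0,\quad\sigma\in\Sp,
\end{equation}
and $(v',w')$ is the pair with coordinates $(z,r,\sigma')$. When particles repel each other with a force proportional to the power $-q$ of their distance, $q>2$, one has
\begin{equation}\label{eq:power}
s=\frac1{q-1},\qquad \gamma=1-4s,\qquad b(\cos\theta)\approx\theta^{-2-2s}.
\end{equation}
Following \cite{ISV}, we call the potential \emph{very soft} if $\gamma+2s<0$. For inverse power laws this means $q\in(2,3)$, that is, $\gamma\in(-3,-1)$.

For $\gamma<-2$, mass and energy bounds are not enough to define the collision operator. Villani \cite{Vil98} overcame this by using the entropy production. To recall his definition, we set $d\mu=r^2drdz$, so that $dvdw=d\sigma d\mu$. For functions on $\Sp$ we write $g'=g(\sigma')$ and
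\[
\cE(g,\psi):=\frac12\iint_{\Sp\times\Sp}(g'-g)(\psi'-\psi)\,b(\sigma\cdot\sigma')\,d\sigma d\sigma',\qquad \cD(g):=\cE(g,\log g).
\]
Functionals on the sphere act on functions of $(v,w)$ through the variable $\sigma$, at fixed $(z,r)$. With $F=f\otimes f$, the entropy and its production are
\[
H(f):=\int_{\R^3}f\log f\,dv,\qquad D(f):=\frac12\int r^\gamma\,\cD(F)\,d\mu .
\]

\begin{defi}\label{def:H}
Let $f_0$ be a probability density with finite energy and entropy. An \emph{H-solution} starting from $f_0$ is a weakly continuous family $(f_t)_{t\geq0}$ of probability densities with bounded energy such that, for all $t\geq0$,
\begin{equation}\label{eq:entineq}
H(f_t)+\int_0^tD(f_{t'})\,dt'\leq H(f_0),
\end{equation}
and, for all $\varphi\in C_c^\infty(\R^3)$, with $\Phi(v,w)=\varphi(v)+\varphi(w)$,
\begin{equation}\label{eq:Hform}
\int\varphi f_t\,dv=\int\varphi f_0\,dv-\frac12\int_0^t\!\!\int r^\gamma\,\cE(F_{t'},\Phi)\,d\mu\,dt'.
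\end{equation}
\end{defi}

H-solutions exist for all times \cite{Vil98}. They are to \eqref{eq:boltz} what Leray's solutions are to the Navier--Stokes equations, and they raise the same two questions: are they smooth, and are they unique? Imbert, Silvestre and Villani \cite{ISV} proved that \emph{smooth} solutions never blow up, because their Fisher information decreases. That computation requires regularity, so it does not apply to a given H-solution. To our knowledge, both questions were open for very soft potentials, even for a datum in the Schwartz class.

\subsection{Main results}

Throughout the paper we assume that
\begin{equation}\label{hyp:data}
H(f_0)<\infty,\qquad m_k(f_0):=\int_{\R^3}\jap{v}^kf_0\,dv<\infty\quad\text{for all }k\geq0 .
\end{equation}

\subsubsection{Regularity and uniqueness for inverse power laws}

We begin with the kernels of physical origin.

\begin{theorem}\label{thm:power}
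Consider the inverse power law kernel \eqref{eq:power} with $q\in(2,3)$. Let $f_0$ satisfy \eqref{hyp:data}, and let $f$ be any H-solution starting from $f_0$.
\begin{enumerate}
\item Equality holds in \eqref{eq:entineq} for all $t\geq0$.
\item The solution is positive and $C^\infty$ on $(0,\infty)\times\R^3$. It decays faster than any power of $|v|$, together with its derivatives, locally uniformly in $t>0$. Its Fisher information is finite and non-increasing on $(0,\infty)$.
\item If $\sqrt{f_0}\in H^a(\R^3)$ for some $a>s-\frac12$, then $f$ is the only H-solution starting from $f_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $s<1$, the third point covers all data with $\sqrt{f_0}\in H^{1/2}$, and in particular those with finite Fisher information. For such data, every approximation of \eqref{eq:boltz} whose limit points are H-solutions has at most one limit point. We do not prove uniqueness under \eqref{hyp:data} alone. In that case our proof shows that two H-solutions which agree at some positive time agree afterwards, so branching can only occur at $t=0$.
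\end{remark}

\begin{remark}
The last step of the proof uses the global smooth solutions of \cite{ISV}. For $q<7/3$, the hypothesis of that existence theorem is checked numerically in \cite[Appendix A]{ISV}. Points (2) and (3) inherit this dependence. Nothing else in the paper relies on numerics.
\end{remark}

\subsubsection{Dissipation of the entropy stored at small scales}

Our starting point is the work of Tabary \cite{Tab26} on propagation of chaos. He shows that the dissipation of the Fisher information $I(f)=\int|\nabla f|^2/f$ controls $1+s$ derivatives of $\sqrt F$ on each collision sphere. This yields an $L^1_tL^p_v$ bound which is strong enough to identify the limit of Kac's particle system. We want to identify an arbitrary H-solution in the same way.

The obstacle is that $I(f_t)$ cannot be differentiated along an H-solution. We replace it with
\begin{equation}\label{def:Psi}
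\Psi_\tau(f):=H(f)-H(P_\tau f)=\int_0^\tau I(P_{\tau'}f)\,d\tau',\qquad P_\tau:=e^{\tau\Delta}.
\end{equation}
This is the entropy carried by the scales below $\sqrt\tau$, and $\Psi_\tau/\tau\to I$ as $\tau\to0$. The first term of $\Psi_\tau$ is governed by the H-theorem and the second by the weak formulation, so both are accessible to H-solutions.

Let $(Y_\ell)_{\ell\geq0}$ be an orthonormal basis of $L^2(\Sp)$ with $-\Delta_\sigma Y_\ell=\lambda_\ell Y_\ell$ and $\lambda_0=0$. For $\psi=\sum\hat\psi^\ell Y_\ell$, $\nu\geq0$ and $u>0$, we define
\[
[\psi]^2_{\nu,u}:=\sum_{\ell\geq1}\lambda_\ell^\nu\min(1,u\lambda_\ell)\,|\hat\psi^\ell|^2 .
\]
Our central estimate is the following.

\begin{theorem}\label{thm:key}
Assume \eqref{hyp:kernel} below. There are constants $c,C,K>0$, depending only on the kernel, with the following property. For every H-solution satisfying \eqref{hyp:data} and every $\tau>0$, the map $t\mapsto\Psi_\tau(f_t)$ is locally absolutely continuous on $[0,\infty)$, and for almost every $t$,
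\begin{equation}\label{eq:key}
\frac{d}{dt}\Psi_\tau(f_t)\leq-c\,\bG_\tau(f_t)+C\,\bR_\tau(f_t),
\end{equation}
where
\[
\bG_\tau(f):=\int r^\gamma[\sqrt F]^2_{s,\tau/r^2}\,d\mu,\qquad
\bR_\tau(f):=\int_{\{Kr^2\geq\tau\}}r^\gamma[\sqrt F]^2_{0,\tau/r^2}\,d\mu .
\]
\end{theorem}

As $\tau\to0$, the quotient $\bG_\tau/\tau$ increases to $\int r^{\gamma-2}\|\sqrt F\|^2_{\dot H^{1+s}(\Sp)}d\mu$, which is the quantity controlled in \cite{Tab26}. The remainder $\bR_\tau$ has $s$ fewer derivatives. It also ignores collisions with relative velocity much smaller than $\sqrt\tau$. For this reason the estimate closes at each scale without any information on the finer ones.

\subsubsection{The result for general kernels}

We now list the properties of the kernel that we use. The first is assumed everywhere:
\begin{equation}\label{hyp:kernel}
s\in(\tfrac12,1),\qquad -3<\gamma<-2s,\qquad C_b^{-1}\theta^{-2-2s}\leq b(\cos\theta)\leq C_b\,\theta^{-2-2s}\quad\text{on }(0,\pi].
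\end{equation}
The second is the monotonicity criterion of \cite{ISV}. Let $\partial_k=(e_k\times\sigma)\cdot\nabla_\sigma$, $k=1,2,3$, be the generators of rotations. Let $\Lambda_b$ be the best constant such that
\[
\frac12\sum_{k=1}^3\iint g\,\big((\partial_k\log g)'-\partial_k\log g\big)^2\,b\,d\sigma d\sigma'\geq\Lambda_b\iint\frac{(g'-g)^2}{g'+g}\,b\,d\sigma d\sigma'
\]
for all smooth, positive, even functions $g$ on $\Sp$. The criterion reads
\begin{equation}\label{hyp:ISV}
\gamma^2\leq4\Lambda_b .
\end{equation}
Finally, we define the critical index
\[
a_*:=-\frac{\gamma+2s}{2}\in(0,1).
\]

\begin{theorem}\label{thm:main}
Assume \eqref{hyp:kernel}, and let $f$ be an H-solution whose datum satisfies \eqref{hyp:data}.
\begin{enumerate}
\item Equality holds in \eqref{eq:entineq} for all $t\geq0$.
\item If \eqref{hyp:ISV} holds and $\gamma+4s>0$, then $f$ has the regularity stated in Theorem~\ref{thm:power}(2).
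\item If \eqref{hyp:ISV} holds and $\sqrt{f_0}\in H^a(\R^3)$ for some $a>a_*$, then $f$ has the same regularity and is the only H-solution starting from $f_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
For inverse power laws with $q\in(2,3)$ we have $\gamma+4s=1$ and $a_*=s-\frac12$. Hypothesis \eqref{hyp:kernel} follows from \eqref{eq:power}, and \eqref{hyp:ISV} is established in \cite{ISV}. Hence Theorem~\ref{thm:main} contains Theorem~\ref{thm:power}. By Sobolev's embedding, the index $a_*$ corresponds to the exponent $3/(3+\gamma+2s)$ in the continuation criterion for classical solutions \cite[Theorem 2.1]{ISV}.
\end{remark}

\subsection{Related literature and proof strategy}

\textbf{Regularity of weak solutions.} Alexandre, Desvillettes, Villani and Wennberg \cite{ADVW} showed that the entropy production controls $\sqrt f$ in $L^2_tH^s_{loc}$. Weighted Lebesgue bounds are given in \cite{CS}. This suffices to prove that weak solutions are smooth when $\gamma>\max(-2s,-1)$, see \cite{AMUXY}, which for inverse power laws means $q>3$. For very soft potentials, the best result we know is that of Golse, Imbert and Silvestre \cite{GIS}. They show that for solutions constructed as in \cite{Vil98}, the set of singular times has Hausdorff dimension at most $|\gamma+2s|/(2s)$. This bound is less than one exactly when $\gamma+4s>0$. In that range, and under \eqref{hyp:kernel} and \eqref{hyp:ISV}, Theorem~\ref{thm:main} shows that the set is empty, however the solution was constructed.

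The entropy identity is known for hard potentials with cutoff \cite{Lu}, and for bounded kernels through the chain rule of Erbar \cite{Erb}.

\textbf{Fisher information and uniqueness.} The monotonicity of the Fisher information for singular interactions was discovered by Guillen and Silvestre \cite{GS} for the Landau equation, and extended to \eqref{eq:boltz} in \cite{ISV}. Its dissipation was exploited by Ji \cite{Ji} for the Landau equation and by Tabary \cite{Tab26} for the Boltzmann equation. These works concern smooth solutions, or limits of approximations chosen to preserve the monotonicity.

The known uniqueness theorems hold in restricted classes. Fournier and Gu\'erin \cite{FG} require $f\in L^1_tL^p_v$ with $p>3/(3+\gamma)$. Dong, Guo and Ji \cite{DGJ} recently proved existence, uniqueness and smoothing for inverse power laws in the critical space $H^{-(\gamma+2s+3/2)}$, with a logarithmic correction. The bounds in Definition~\ref{def:H} do not place a solution in either class. For the Landau equation, weak--strong uniqueness was obtained in \cite{Tab25} by a relative entropy method, which needs bounds on the logarithmic derivatives of the strong solution. We argue differently, by proving regularity of the weak solution itself.

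\textbf{Strategy of proof.} For Maxwell molecules, Gaussian convolution commutes with the collision operator \cite{Bob}, and convexity then shows that $\Psi_\tau$ decreases. This structure is used in \cite{CC,TV,Erb}. For $\gamma<0$ we must estimate the commutator between $P_\tau$ and the weight $r^\gamma$. It plays the role of the energy flux in the work of Constantin, E and Titi \cite{CET} on the Euler equations.

We write the heat flow in $y$ as a random change of radius followed by the spherical heat flow at a random time. An elementary inequality then reduces Theorem~\ref{thm:key} to a statement on a single sphere, where there are two regimes. If $r\gtrsim\sqrt\tau$, the spherical heat flow lowers $\cD$ by a time integral of the Fisher dissipation, which we bound from below with the subordination argument of \cite{Tab26}. If $r\ll\sqrt\tau$, the weight changes by the large factor $(\sqrt\tau/r)^{|\gamma|}$. However $F$ is even in $\sigma$, so the spherical flow damps $\cD$ by $(r/\sqrt\tau)^3$, and the damping wins because $\gamma>-3$.

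We then return to one particle. A Fourier argument in the spirit of \cite{ADVW} shows that $\bG_\tau$ controls a truncated Sobolev norm of $\sqrt f$. This norm absorbs $\bR_\tau$ as long as $f$ is subcritical at the scales \emph{above} $\sqrt\tau$. Therefore any H-solution gains almost $s$ derivatives right after a time at which $\sqrt f\in H^a$ with $a>a_*$. It then belongs to the class of \cite{FG}, and coincides with the smooth solution of \cite{ISV}.

\subsection{Notation and layout}

We write $\jap{v}=(1+|v|^2)^{1/2}$. The semigroup $P_\tau$ acts on $\R^3$ or $\R^6$, and $G_\tau$ is its kernel on $\R^3$. The heat semigroup on the sphere is $S_u=e^{u\Delta_\sigma}$. The Fourier transform is unitary. Positive constants $c,C$ may change from line to line.

Section~\ref{sec:sphere} contains the inequalities on the sphere. Section~\ref{sec:H} proves the entropy identity and Theorem~\ref{thm:key}. Section~\ref{sec:reg} proves regularity and uniqueness. Appendix~\ref{app} justifies the routine manipulations of the weak formulation.

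\section{Inequalities on the sphere}\label{sec:sphere}

\subsection{Preliminaries}

For a non-negative $g\in L^1(\Sp)$, we let
\[
\cH(g):=\iint\big(\sqrt{g'}-\sqrt g\big)^2\,b\,d\sigma d\sigma',\qquad \cI(g):=\int\frac{|\nabla_\sigma g|^2}{g}\,d\sigma .
\]
We have $\Delta_\sigma=\sum_k\partial_k^2$ and $|\nabla_\sigma\psi|^2=\sum_k(\partial_k\psi)^2$. In particular $S_ug$ is an average of rotated copies of $g$. The functionals $\cD$, $\cH$ and $\cI$ are convex and invariant under rotations. By Jensen's inequality they are \emph{non-increasing along $S_u$}, and this holds for any kernel $b\geq0$.

The fractional Laplacian is given by subordination:
\begin{equation}\label{eq:sub}
(-\Delta_\sigma)^sg=c_s\int_0^\infty(g-S_ug)\,u^{-1-s}du .
\end{equation}
Its kernel $\chi_s(\cos\theta)$ is comparable to $\theta^{-2-2s}$, hence to $b$. Together with $(a'-a)\log(a'/a)\geq4(\sqrt{a'}-\sqrt a)^2$, this gives
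\begin{equation}\label{eq:HD}
c\sum_\ell\lambda_\ell^s\big|\widehat{\sqrt g}^{\,\ell}\big|^2\leq\cH(g)\leq C\sum_\ell\lambda_\ell^s\big|\widehat{\sqrt g}^{\,\ell}\big|^2,\qquad 2\cH(g)\leq\cD(g).
\end{equation}
In particular $[\sqrt g]^2_{s,u}\leq C\cD(g)$ for all $u$, and $\cH(g)\leq C\cI(g)$.

The next lemma is contained in \cite[Lemma 2.2 and Proposition 2.3]{Tab26}.

\begin{lemma}\label{lem:K}
Let $g$ be smooth and positive. Set $\psi_u=\sqrt{S_ug}$ and $\cK(u)=-\frac{d}{du}\cI(S_ug)$. Then
\[
\cK(u)\geq c\big(\|\Delta_\sigma\psi_u\|_{L^2}^2+\|\partial_u\psi_u\|_{L^2}^2\big).
\]
\end{lemma}

\begin{proof}
We drop the index $u$. By \cite[Lemma 2.2]{Tab26}, $\cK=2\sum_{k,l}\int\psi^2(\partial_k\partial_l\log\psi^2)^2$. An integration by parts gives $\int\partial_k^2\psi\,(\partial_k\psi)^2/\psi=\frac13\int(\partial_k\psi)^4/\psi^2$. Keeping only the terms with $k=l$, we get
\[
\cK\geq8\sum_k\int\Big(\partial_k^2\psi-\frac{(\partial_k\psi)^2}{\psi}\Big)^2=8\sum_k\int\Big((\partial_k^2\psi)^2+\frac{(\partial_k\psi)^4}{3\psi^2}\Big).
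\]
This controls the squared $L^2$ norms of $\Delta_\sigma\psi$ and of $|\nabla_\sigma\psi|^2/\psi$. The sum of these two functions is $\partial_u\psi$.
\end{proof}

\subsection{Decay of the entropy production along the heat flow}

The following inequality is a finite-time version of \cite[Theorem 1.7]{Tab26}, which one recovers by dividing by $u$ and letting $u\to0$. The use of subordination and convexity in Step 1 is taken from there.

\begin{prop}\label{prop:gap}
For all $u>0$ and all non-negative $g\in L^1(\Sp)$ with $\cD(g)<\infty$,
\[
\cD(g)-\cD(S_ug)\geq c\,[\sqrt g]^2_{s,u}.
\]
\end{prop}

\begin{proof}
We may assume that $g$ is smooth and positive. Indeed, for general $g\not\equiv0$ we apply the result to $S_\eta g$, use $\cD(S_\eta g)\leq\cD(g)$, and let $\eta\to0$ with Fatou's lemma. We may also assume that $b=\chi_s$, because $b-c\chi_s\geq0$ and the corresponding part of $\cD$ is non-increasing along the flow. We write $g_x=S_xg$.

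\textit{Step 1.} Now $\cD(g)=\int\log g\,(-\Delta_\sigma)^sg$. Since $(-\Delta_\sigma)^s$ commutes with $\Delta_\sigma$,
\[
-\frac{d}{dx}\cD(g_x)=-\int\Big(\Delta_\sigma\log g_x+\frac{\Delta_\sigma g_x}{g_x}\Big)(-\Delta_\sigma)^sg_x\,d\sigma=\jap{\cI'(g_x),(-\Delta_\sigma)^sg_x},
\]
where $\cI'$ is the G\^ateaux derivative. The right-hand side is the dissipation of the Fisher information along the fractional heat flow. By \eqref{eq:sub} and the convexity of $\cI$, it is at least
\[
c_s\int_0^\infty\big(\cI(g_x)-\cI(g_{x+x'})\big)(x')^{-1-s}dx'=\frac{c_s}{s}\int_x^\infty\cK(x')\,(x'-x)^{-s}dx'.
\]
We use $(x'-x)^{-s}\geq(x')^{-s}$ and integrate over $x\in(0,u)$. This gives
\begin{equation}\label{eq:gapK}
\cD(g)-\cD(g_u)\geq c\int_0^\infty\cK(x)\,\omega(x)\,dx,\qquad\omega(x):=x^{-s}\min(x,u).
\end{equation}

\textit{Step 2.} Fix $\ell\geq1$, and let $\phi(x)$ be the coefficient of $\sqrt{g_x}$ on $Y_\ell$. We have
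\[
|\phi(0)|\leq\int_0^{1/\lambda_\ell}\big(\lambda_\ell|\phi|+|\dot\phi|\big)dx,\qquad
\int_0^{1/\lambda_\ell}\frac{dx}{\omega(x)}\leq\int_0^{1/\lambda_\ell}\Big(x^{s-1}+\frac{x^s}{u}\Big)dx\leq\frac{C}{\lambda_\ell^s\min(1,u\lambda_\ell)}.
\]
By the Cauchy--Schwarz inequality,
\[
\lambda_\ell^s\min(1,u\lambda_\ell)\,|\phi(0)|^2\leq C\int_0^\infty\big(\lambda_\ell^2|\phi|^2+|\dot\phi|^2\big)\,\omega\,dx .
\]
We sum over $\ell$ and conclude with Lemma~\ref{lem:K} and \eqref{eq:gapK}.
\end{proof}

We also need two upper bounds. The exact rate in the second one will matter.

\begin{lemma}\label{lem:decay}
For all $u>0$ and all non-negative $g\in L^1(\Sp)$,
\begin{equation}\label{eq:smooth}
\cH(S_ug)\leq C(1+u^{-2})\,[\sqrt g]^2_{0,1}.
\end{equation}
If $g$ is even, then
\begin{equation}\label{eq:twelve}
\cD(S_ug)\leq Ce^{-12u}\,\cD(g).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar g$ be the mean of $g$, which we may assume positive. Since $8\pi[\sqrt g]^2_{0,1}=\iint(\sqrt{g'}-\sqrt g)^2$, the Cauchy--Schwarz inequality gives
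\begin{equation}\label{eq:L1}
\|g-\bar g\|_{L^1}^2\leq C\,\bar g\,[\sqrt g]^2_{0,1}.
\end{equation}
The functional $\cI$ is non-increasing along the heat flow, and it is the rate of decrease of the entropy. Hence
\[
\frac u2\,\cI(S_ug)\leq\int S_{u/2}g\,\log\frac{S_{u/2}g}{\bar g}\leq\frac{\|S_{u/2}(g-\bar g)\|^2_{L^2}}{\bar g}\leq C(1+u^{-1})\frac{\|g-\bar g\|_{L^1}^2}{\bar g}.
\]
Combined with $\cH\leq C\cI$ and \eqref{eq:L1}, this proves \eqref{eq:smooth}.

For $u\leq1$, the bound \eqref{eq:twelve} follows from monotonicity. Let $u\geq1$. Then $S_ug\geq c\bar g$. The smallest eigenvalue of $-\Delta_\sigma$ on even functions of mean zero is $6$, so $\|\nabla_\sigma S_ug\|_{L^\infty}\leq Ce^{-6u}\|g-\bar g\|_{L^1}$. Since $\theta^2b$ is integrable,
\[
\cD(S_ug)\leq C\,\frac{\|\nabla_\sigma S_ug\|_{L^\infty}^2}{\inf S_ug}\leq Ce^{-12u}[\sqrt g]^2_{0,1}\leq Ce^{-12u}\cD(g).\qedhere
\]
\end{proof}

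\subsection{The heat flow at a random time}

Consider the Brownian motion in $\R^3$ with generator $\Delta$, started from a unit vector. Let $\varrho_u$ be its norm at time $u$, and set
\[
A_u:=\int_0^u\varrho_x^{-2}dx,\qquad\fe_u:=2\big(\varrho_u^\gamma+\varrho_u^{-\gamma}-2\big)\geq0 .
\]
The variable $A_u$ is the clock of the angular motion, and $\fe_u$ measures the change of the weight $r^\gamma$. In Section~\ref{sec:H}, the entropy production after smoothing will be bounded in terms of
\[
\cT_u(g):=\E\big[\cD(S_{A_u}g)+\fe_u\,\cH(S_{A_u}g)\big].
\]

\begin{lemma}\label{lem:bessel}
The following estimates hold.
\begin{enumerate}
\item For all $u>0$, $\mathbb P\big(A_u\geq\frac14\min(u,1)\big)\geq c$.
\item For all $K>0$ and $0<u\leq K$, $\E[\fe_u]\leq C_Ku$ and $\E[\fe_uA_u^{-2}]\leq C_Ku^{-1}$.
\item $\E[(1+\fe_u)e^{-12A_u}]\to0$ as $u\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
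\textit{Point (1).} The inequality on $A_u$ holds on the event $\{\sup_{[0,1]}\varrho\leq2\}$, which has positive probability.

\textit{Point (2).} Choose $p>1$ with $p|\gamma|<3$. On $\{\varrho_u\geq\frac12\}$ we have $\fe_u\leq C(|\varrho_u-1|^2+|\varrho_u-1|^3)$, and $|\varrho_u-1|$ is at most the norm of the Brownian increment. On the complement we use the Gaussian density:
\[
\E\big[\fe_u^p\mathbf 1_{\varrho_u<1/2}\big]\leq Cu^{-3/2}e^{-1/(16u)}\int_0^{1/2}x^{2+p\gamma}dx .
\]
Hence $\E[\fe_u^p]\leq C_Ku^p$. Moreover $A_u^{-1}\leq u^{-1}\sup_{[0,K]}\varrho^2$, and this supremum has moments of all orders. Both bounds follow from H\"older's inequality.

\textit{Point (3).} We have $\Delta|y|^3=12|y|$ in $\R^3$. By It\^o's formula, $\varrho_u^3e^{-12A_u}$ is a non-negative local martingale, so
\[
\E\big[\varrho_u^3e^{-12A_u}\big]\leq1 .
\]
For any $R\geq1$, we have $1+\fe_u\leq CR^{|\gamma|-3}\varrho_u^3+CR^{2|\gamma|}\varrho_u^\gamma$, as one sees by distinguishing $\varrho_u\geq R$ from $\varrho_u<R$. Since $\gamma>-3$, we also have $\E[\varrho_u^\gamma]\leq Cu^{\gamma/2}$. Therefore
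\[
\limsup_{u\to\infty}\E\big[(1+\fe_u)e^{-12A_u}\big]\leq CR^{|\gamma|-3},
\]
and we let $R\to\infty$.
\end{proof}

\begin{prop}\label{prop:T}
There are $c,C,K>0$ such that, for all $u>0$ and all even non-negative $g\in L^1(\Sp)$ with $\cD(g)<\infty$,
\begin{align}
\cT_u(g)&\leq\big(1+C\min(u,1)\big)\,\cD(g),\label{eq:T1}\\
\cD(g)-\cT_u(g)&\geq c\,[\sqrt g]^2_{s,u}-C\,\mathbf 1_{u\leq K}\,[\sqrt g]^2_{0,u}.\label{eq:T2}
\end{align}
\end{prop}

\begin{proof}
\textit{Step 1: large $u$.} By \eqref{eq:HD}, \eqref{eq:twelve} and Lemma~\ref{lem:bessel}(3), there is $K\geq1$ such that $\cT_u(g)\leq\frac12\cD(g)$ for all $u>K$. Both inequalities follow in this range. For $u\leq K$, monotonicity and Lemma~\ref{lem:bessel}(2) give \eqref{eq:T1}. It remains to prove \eqref{eq:T2} for $u\leq K$.

\textit{Step 2: the gain.} The quantity $\cD(g)-\cD(S_xg)$ is non-negative and non-decreasing in $x$. By Lemma~\ref{lem:bessel}(1) and Proposition~\ref{prop:gap},
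\[
\cD(g)-\E\big[\cD(S_{A_u}g)\big]\geq c\,[\sqrt g]^2_{s,\min(u,1)/4}\geq c_0\,[\sqrt g]^2_{s,u}.
\]
In the last inequality we used that $\lambda_\ell\geq2$ for $\ell\geq1$.

\textit{Step 3: the loss.} For $\lambda\geq1$ we have $u\lambda^s\leq u\lambda^s\min(1,u\lambda)+\min(1,u\lambda)$. So by monotonicity, Lemma~\ref{lem:bessel}(2) and \eqref{eq:HD},
\[
\E\big[\fe_u\cH(S_{A_u}g)\big]\leq Cu\,\cH(g)\leq C_1u\,[\sqrt g]^2_{s,u}+C_1[\sqrt g]^2_{0,u}.
\]
This proves \eqref{eq:T2} for $u\leq u_0:=\min(1,c_0/(2C_1))$. For $u_0\leq u\leq K$, we use \eqref{eq:smooth} and Lemma~\ref{lem:bessel}(2) instead. They give
\[
\E\big[\fe_u\cH(S_{A_u}g)\big]\leq C[\sqrt g]^2_{0,1}\leq Cu_0^{-1}[\sqrt g]^2_{0,u}.\qedhere
\]
\end{proof}

\section{The H-theorem, scale by scale}\label{sec:H}

\subsection{Entropy production after Gaussian smoothing}

Let $f$ be a probability density with $D(f)+m_6(f)<\infty$. For $\tau>0$ we define
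\begin{equation}\label{def:Dtau}
D_\tau(f):=\frac12\int r^\gamma\,\cE\big(F,P_\tau\log P_\tau F\big)\,d\mu .
\end{equation}
Note that $P_\tau\log P_\tau F=\varphi(v)+\varphi(w)$ with $\varphi=P_\tau\log P_\tau f$. The following facts are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:calculus}
The integral \eqref{def:Dtau} converges absolutely in $(z,r,\sigma,\sigma')$. Moreover, let $f$ be an H-solution satisfying \eqref{hyp:data}.
\begin{enumerate}
\item All moments $m_k(f_t)$ are bounded on bounded time intervals.
\item For all $\tau>0$, the map $t\mapsto D_\tau(f_t)$ is locally integrable, and for all $t\geq0$,
\[
H(P_\tau f_t)=H(P_\tau f_0)-\int_0^tD_\tau(f_{t'})\,dt'.
\]
\item Suppose that $f\in L^1([t_0,t_1],L^p(\R^3))$ with $p>3/(3+\gamma)$. Then $f$ is a weak solution on $[t_0,t_1]$ in the usual sense: for all $\varphi\in C^2$ with bounded second derivatives,
\begin{equation}\label{eq:weak}
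\frac{d}{dt}\int\varphi f_t\,dv=\frac12\iint r^\gamma F_t\,\Big(\mathrm{p.v.}\!\int_{\Sp}(\Phi'-\Phi)\,b\,d\sigma'\Big)dvdw .
\end{equation}
\end{enumerate}
\end{lemma}

The comparison between $D_\tau$ and $D$ rests on a scalar inequality. For $\rho=1$, it expresses the convexity of $(a,a')\mapsto(a-a')\log(a/a')$.

\begin{lemma}\label{lem:scalar}
For all $a,a',\rho>0$ and $l\in\R$,
\[
\rho(a-a')\,l\leq\rho(a-a')\log\frac{a}{a'}+4(\rho-1)^2\big(\sqrt a-\sqrt{a'}\big)^2+a(e^{-l}-1)+a'(e^l-1).
\]
\end{lemma}

\begin{proof}
The statement is invariant under $(a,a',l)\mapsto(a',a,-l)$, so we assume $a\geq a'$. Let $d=l-\log(a/a')$ and $j(d)=e^d-1-d\geq0$. Then
\[
a(e^{-l}-1)+a'(e^l-1)=a\,j(d)+a'j(-d)+(a-a')d .
\]
It is therefore enough to show that $(\rho-1)(a-a')d\leq a\,j(d)+4(\rho-1)^2(\sqrt a-\sqrt{a'})^2$. Let $x=(\rho-1)(a-a')/a$, so that $x>-1$. Maximizing over $d$, we find
\[
xd-j(d)\leq(1+x)\log(1+x)-x\leq x^2 .
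\]
We multiply by $a$ and use $(a-a')^2/a\leq4(\sqrt a-\sqrt{a'})^2$.
\end{proof}

\begin{prop}\label{prop:Dtau}
If $D(f)+m_6(f)<\infty$, then for all $\tau>0$,
\[
D_\tau(f)\leq\frac12\int r^\gamma\,\cT_{\tau/r^2}(F)\,d\mu .
\]
\end{prop}

\begin{proof}
We may replace $b$ with $\min(b,n)$. Indeed, this decreases the right-hand side, while the left-hand side converges as $n\to\infty$ by dominated convergence. So we assume that $b$ is bounded.

\textit{Step 1.} The skew-product decomposition of Brownian motion \cite[Section 7.15]{IM} and Brownian scaling give, for a function $\Theta$ on $\R^6$,
\begin{equation}\label{eq:skew}
P_\tau\Theta(z,r,\cdot)=\E\big[S_{A_u}\Theta(Z,r\varrho_u,\cdot)\big],\qquad u=\tau/r^2 .
\end{equation}
Here $Z$ has density $G_\tau(\cdot-z)$ and is independent of $\varrho$.

Let $U=\log P_\tau F$. It is bounded above, and by Jensen's inequality it is bounded below by a quadratic polynomial. Fix $(z,r)$ such that $g=F(z,r,\cdot)$ is integrable. The operator $S_x$ is self-adjoint and commutes with convolution by $b$ on the sphere. So \eqref{eq:skew} yields
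\begin{equation}\label{eq:Eskew}
\cE\big(g,P_\tau U(z,r,\cdot)\big)=\E\Big[\cE\big(S_{A_u}g,U(Z,r\varrho_u,\cdot)\big)\Big].
\end{equation}

\textit{Step 2.} We introduce the function
\[
\Theta(z,r,\sigma):=r^\gamma\int_{\Sp}\big(e^{U'-U}-1\big)\,b\,d\sigma'=\frac{r^\gamma}{P_\tau F}\int_{\Sp}\big((P_\tau F)'-P_\tau F\big)\,b\,d\sigma'.
\]
We have $\int|\Theta|P_\tau F\leq C\int r^\gamma P_\tau F$, which is finite because $P_\tau f$ is bounded and $\gamma>-3$. Exchanging $\sigma$ and $\sigma'$, we obtain
\begin{equation}\label{eq:null}
\int_{\R^6}F\,P_\tau\Theta=\int_{\R^6}\Theta\,P_\tau F=0 .
\end{equation}

\textit{Step 3.} If $g\not\equiv0$, we apply Lemma~\ref{lem:scalar} inside the expectation \eqref{eq:Eskew}, with
\[
a=S_{A_u}g(\sigma),\quad a'=S_{A_u}g(\sigma'),\quad l=U(Z,r\varrho_u,\sigma)-U(Z,r\varrho_u,\sigma'),\quad\rho=\varrho_u^{-\gamma}.
\]
We multiply by $\frac12(r\varrho_u)^\gamma b$, integrate in $\sigma$ and $\sigma'$, and take the expectation. Observe that $(r\varrho_u)^\gamma=r^\gamma/\rho$ and $2(\rho-1)^2/\rho=\fe_u$. Hence
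\[
r^\gamma\cE\big(g,P_\tau U(z,r,\cdot)\big)\leq r^\gamma\cT_u(g)+\E\int_{\Sp}S_{A_u}g\;\Theta(Z,r\varrho_u,\cdot)\,d\sigma .
\]
This also holds if $g\equiv0$. By \eqref{eq:skew}, the last term equals $\int_{\Sp}F\,P_\tau\Theta\,d\sigma$. We integrate against $\mu$ and use \eqref{eq:null}.
\end{proof}

\subsection{The entropy identity and the dissipation estimate}

Exchanging $v$ and $w$ turns $\sigma$ into $-\sigma$. So $F=f\otimes f$ is even on each sphere, and Proposition~\ref{prop:T} applies to it.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
By Proposition~\ref{prop:Dtau} and \eqref{eq:T1},
\[
\int_0^tD_\tau(f_{t'})\,dt'\leq\frac12\int_0^t\!\!\int\big(1+C\min(\tau/r^2,1)\big)\,r^\gamma\,\cD(F_{t'})\,d\mu\,dt'.
\]
By dominated convergence, the right-hand side tends to $\int_0^tD(f_{t'})dt'$ as $\tau\to0$. We also have $H(f_t)\geq H(P_\tau f_t)$ and $H(P_\tau f_0)\to H(f_0)$. Lemma~\ref{lem:calculus}(2) then gives
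\[
H(f_t)\geq H(f_0)-\int_0^tD(f_{t'})\,dt',
\]
which is the reverse of \eqref{eq:entineq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
By the entropy identity and Lemma~\ref{lem:calculus}(2), $\Psi_\tau(f_t)$ is locally absolutely continuous, with derivative $D_\tau(f_t)-D(f_t)$. Consider a time at which $D(f_t)<\infty$. Then $\bG_\tau(f_t)$ and $\bR_\tau(f_t)$ are finite by \eqref{eq:HD}. Proposition~\ref{prop:Dtau} and \eqref{eq:T2} give
\[
D(f_t)-D_\tau(f_t)\geq\frac12\int r^\gamma\big(\cD(F_t)-\cT_{\tau/r^2}(F_t)\big)d\mu\geq c\,\bG_\tau(f_t)-C\,\bR_\tau(f_t).\qedhere
\]
\end{proof}

\section{Propagating regularity}\label{sec:reg}

In this section $h=\sqrt f$, and $\tau=\eps^2$ with $0<\eps\leq1$. Constants may depend on upper bounds for the entropy and the moments of $f$, but never on $\eps$. Along an H-solution, they are uniform on bounded time intervals, by \eqref{eq:entineq} and Lemma~\ref{lem:calculus}(1).

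\subsection{Truncated Sobolev norms}

For $\nu,a\in[0,1]$ and $\phi\in L^2(\R^3)$, we define
\[
\|\phi\|^2_{\nu,\eps}:=\int\jap{\xi}^{2\nu}\min(1,\eps\jap{\xi})^2|\hat\phi|^2d\xi,\qquad
\cN_{a,\eps}(\phi):=\int\min(\jap{\xi},\eps^{-1})^{2a}|\hat\phi|^2d\xi .
\]
Both weights satisfy $W(\xi)\leq C\jap{\xi-\xi'}^4W(\xi')$, and so does the weight of $H^\nu$ for $\nu\leq2$. Hence multiplication by a function $\chi$ is bounded for the associated norms, with operator norm at most $C\int\jap{\xi}^2|\hat\chi|\,d\xi$.

We call $\eta$ \emph{dyadic} if $\eta=2^{-j}$ for some integer $j\geq0$. By considering the smallest dyadic $\eta\geq\max(\eps,\jap{\xi}^{-1})$, we see that
\begin{equation}\label{eq:dyadic}
\min(\jap{\xi},\eps^{-1})^{2a}\leq4\sum_{\eta\geq\eps\text{ dyadic}}\eta^{-2a}\min(1,\eta\jap{\xi})^2 .
\end{equation}

\begin{lemma}\label{lem:Psi}
For any $a\in(0,1]$,
\[
\|h\|^2_{0,\eps}\leq C\big(\Psi_{\eps^2}(f)+\eps^2\big),\qquad\Psi_{\eps^2}(f)\leq C_a\,\eps^{2a}\|h\|^2_{H^a}.
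\]
\end{lemma}

\begin{proof}
The quantity $\Psi_\tau(f)$ is the average, against $G_\tau(x)dx$, of the relative entropy of $f(\cdot-x)$ with respect to $P_\tau f$. Relative entropy dominates the squared $L^2$ distance between square roots. Since the mean minimizes the quadratic deviation,
\[
\Psi_\tau(f)\geq\int G_\tau(x)\big\|h(\cdot-x)-\sqrt{P_\tau f}\big\|_{L^2}^2dx\geq\|h\|^2_{L^2}-\|P_\tau h\|^2_{L^2}=\int\big(1-e^{-2\tau|\xi|^2}\big)|\hat h|^2d\xi .
\]
This gives the first inequality.

For the second one, we write $\nabla P_\tau f(v)=\int\nabla G_\tau(x)\big(h(v-x)^2-(P_\tau h(v))^2\big)dx$. We factor the difference of squares and use $(P_\tau h)^2\leq P_\tau f$. The Cauchy--Schwarz inequality then gives
\[
I(P_\tau f)\leq4\int\frac{|\nabla G_\tau(x)|^2}{G_\tau(x)}\,\|h(\cdot-x)-P_\tau h\|_{L^2}^2\,dx .
\]
The squared norm is at most $C(|x|^{2a}+\tau^a)\|h\|_{H^a}^2$. So $I(P_\tau f)\leq C\tau^{a-1}\|h\|^2_{H^a}$, and we conclude with de Bruijn's identity \eqref{def:Psi}.
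\end{proof}

We fix a smooth function $\zeta$ with values in $[0,1]$, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. For $n\in\mathbb Z^3$ we let $h_n:=\zeta(\cdot-n)h$. The moment bounds give
\begin{equation}\label{eq:tail}
\|h_n\|_{L^2}\leq C_k\jap{n}^{-k}\quad\text{for all }k .
\end{equation}

\subsection{From two particles to one}

We first show that $\bG_\tau$ controls $h$ at every frequency. In Fourier variables, a high frequency paired with a bounded one occupies a small cap of its collision sphere, and this forces angular oscillation.

\begin{prop}\label{prop:coercive}
For all $n\in\mathbb Z^3$,
\[
\|h_n\|^2_{s,\eps}\leq C\jap{n}^5\big(\bG_{\eps^2}(f)+\eps^2\big).
\]
\end{prop}

\begin{proof}
\textit{Step 1: removing the weight.} Let $R=\jap{n}$ and $\phi(v)=e^{-|v|^2/R^2}h(v)$. The functions $\zeta(v-n)e^{|v|^2/R^2}$ have supports of fixed size and derivatives bounded uniformly in $n$. Hence $\|h_n\|_{s,\eps}\leq C\|\phi\|_{s,\eps}$.

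We have $\phi\otimes\phi=e^{-(|z|^2+r^2)/R^2}\sqrt F$, and the Gaussian factor is constant on each sphere. Moreover
\[
[\,\cdot\,]^2_{s,\tau}\leq\max(1,r^2)\,[\,\cdot\,]^2_{s,\tau/r^2},\qquad\max(1,r^2)\,e^{-2r^2/R^2}\leq CR^{2-\gamma}r^\gamma .
\]
The Fourier transform on $\R^6$ is unitary and commutes with rotations of $y$. So it commutes with the spectral projections of $\Delta_\sigma$. Using the coordinates \eqref{eq:coord} for the pair of frequencies $(\xi,\xi_*)$, we get
\begin{equation}\label{eq:fourier}
\int[\hat\phi\otimes\hat\phi]^2_{s,\tau}\,d\mu=\int[\phi\otimes\phi]^2_{s,\tau}\,d\mu\leq CR^5\,\bG_\tau(f).
\end{equation}

\textit{Step 2: mass at low frequencies.} By the energy and entropy bounds, $f$ has mass at least $\frac12$ on the set $\{|v|\leq R_0,\ f\leq R_0\}$ for some $R_0$. Hence $\int\phi\,e^{-|v|^2}dv\geq c$. Since $\|\phi\|_{L^2}\leq1$, Plancherel's theorem provides $L\geq1$ and $\kappa>0$, independent of $n$, such that
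\[
\int_{|\xi|\leq L}|\hat\phi|^2d\xi\geq\kappa .
\]

\textit{Step 3: an uncertainty principle.} Let $\delta\in(0,1)$ and $E_0=5L+\delta^{-1}$. The quantity $E=(|\xi|^2+|\xi_*|^2)^{1/2}=(|z|^2+r^2)^{1/2}$ is constant on each sphere. Consider a sphere with $E\geq E_0$, and the cap
\[
\Gamma:=\{\sigma:|\xi_*|\leq L\}=\{\sigma:|z-r\sigma|\leq\sqrt2L\}.
\]
If $\Gamma$ is not empty, then $|z|\leq r+\sqrt2L$, and so $r\geq E/2$. In all cases $|\Gamma|\leq CL^2/E^2$.

The projection on the eigenvalues $\lambda_\ell\leq\delta^2E^2$ has rank at most $C\delta^2E^2$. By the addition theorem, it maps $L^2$ to $L^\infty$ with norm at most $C\delta E$. Let $M(x)=x^s\min(1,\tau x)$. This function is increasing, and $M(\delta^2x)\geq\delta^4M(x)$. Splitting any $\psi\in L^2(\Sp)$ with this projection, we obtain
\begin{equation}\label{eq:uncertainty}
\int_\Gamma|\psi|^2d\sigma\leq\frac{2\,[\psi]^2_{s,\tau}}{\delta^4M(E^2)}+C_2L^2\delta^2\int_{\Sp}|\psi|^2d\sigma,
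\end{equation}
with an absolute constant $C_2$.

\textit{Step 4: conclusion.} Let $M_N=\min(M,N)$ and $J_N=\int M_N(|\xi|^2)|\hat\phi|^2d\xi<\infty$. We apply \eqref{eq:uncertainty} to $\psi=\hat\phi\otimes\hat\phi$, multiply by $M_N(E^2)$, and integrate against $\mu$ over $\{E\geq E_0\}$. By Step 2, the left-hand side is at least
\[
\kappa\int_{|\xi|\geq E_0}M_N(|\xi|^2)|\hat\phi|^2d\xi\geq\kappa\,(J_N-E_0^4\tau).
\]
On the right-hand side we use $M_N(E^2)\leq4M_N(|\xi|^2)+4M_N(|\xi_*|^2)$ and \eqref{eq:fourier}. This gives
\[
\kappa\,(J_N-E_0^4\tau)\leq C\delta^{-4}R^5\,\bG_\tau(f)+8C_2L^2\delta^2J_N .
\]
We choose $\delta$ such that $8C_2L^2\delta^2\leq\kappa/2$, absorb the last term, and let $N\to\infty$. The result follows, because $\jap{\xi}^{2s}\min(1,\eps\jap{\xi})^2\leq C(M(|\xi|^2)+\tau)$.
\end{proof}

We now turn to the remainder.

\begin{lemma}\label{lem:remainder}
Let $0<a_1<\min(1,|\gamma|/2)$ and $\nu=|\gamma|/2-a_1$, and assume that $\nu\leq1$. Then
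\[
\bR_{\eps^2}(f)\leq C\|h\|^2_{0,\eps}+C\sum_{n\in\mathbb Z^3}\cN_{a_1,\eps}(h_n)\,\|h_n\|^2_{\nu,\eps}.
\]
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $\phi\in L^2(\R^3)$. We write $\phi=\phi^\flat+\phi^\sharp$, where $\phi^\flat$ carries the frequencies $\jap{\xi}\leq\eps^{-1}$. On the sphere we have
\[
[\psi_1+\psi_2]^2_{0,u}\leq2u\|\nabla_\sigma\psi_1\|^2_{L^2}+2\|\psi_2\|_{L^2}^2 .
\]
We take $u=\eps^2/r^2$, $\psi_1=\phi^\flat\otimes\phi^\flat$ and $\psi_2=\phi\otimes\phi-\psi_1$, and we use $|\nabla_\sigma\psi_1|\leq r|\nabla_y\psi_1|$. For any weight $\beta(r)\geq0$, symmetry in $v$ and $w$ then gives
\begin{equation}\label{eq:split}
\int\beta\,[\phi\otimes\phi]^2_{0,\eps^2/r^2}\,d\mu\leq C\iint\beta\,\big(\eps^2|\nabla\phi^\flat|^2+|\phi^\sharp|^2\big)(v)\,\big(|\phi^\flat|^2+|\phi^\sharp|^2\big)(w)\,dvdw .
\end{equation}
With $\phi=h$ and $\beta=1$, this bounds the part of $\bR_{\eps^2}$ where $r\geq1$ by $C\|h\|^2_{0,\eps}$.

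\textit{Step 2.} Now let $\beta=r^\gamma\mathbf 1_{Kr^2\geq\eps^2}$, so that $\beta\leq C\min(|v-w|^\gamma,\eps^\gamma)$. Since $\nu+a_1=|\gamma|/2<\frac32$, the Hardy--Littlewood--Sobolev and Sobolev inequalities give
\[
\iint|v-w|^\gamma|\phi_1(v)|^2|\phi_2(w)|^2dvdw\leq C\|\phi_1\|^2_{H^\nu}\|\phi_2\|^2_{H^{a_1}}.
\]
So the terms of \eqref{eq:split} containing $\phi^\flat(w)$ are at most $C\|\phi\|^2_{\nu,\eps}\,\cN_{a_1,\eps}(\phi)$. The terms containing $\phi^\sharp(w)$ are at most $C\eps^\gamma\|\phi\|^2_{0,\eps}\|\phi^\sharp\|_{L^2}^2$. They obey the same bound, because
\[
\|\phi\|^2_{0,\eps}\leq\eps^{2a_1}\cN_{a_1,\eps}(\phi),\qquad\|\phi^\sharp\|^2_{L^2}\leq\eps^{2\nu}\|\phi\|^2_{\nu,\eps},\qquad\gamma+2a_1+2\nu=0 .
\]
Finally, suppose that $r\leq1$ and that the midpoint $z/\sqrt2$ lies in the unit cube centered at $n$. Then $\sqrt F=h_n\otimes h_n$ on the whole sphere. We apply the above bound to $\phi=h_n$ and sum over $n$.
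\end{proof}

\subsection{The gain of regularity and the \texorpdfstring{$L^1_tL^p_v$}{L1Lp} estimate}

From now on, $f$ is an H-solution satisfying \eqref{hyp:data}. The polynomial loss in Proposition~\ref{prop:coercive} is harmless, by the following interpolation.

\begin{lemma}\label{lem:sum}
Let $J$ be a bounded time interval and $0<\nu<\nu'\leq2$. Suppose that $\int_J\|h_n\|^2_{H^{\nu'}}dt\leq C\jap{n}^5$ for all $n$. Then $\jap{v}^kh\in L^2(J,H^\nu)$ for all $k$.
\end{lemma}

\begin{proof}
Interpolating with \eqref{eq:tail}, we see that $\|h_n\|_{L^2(J,H^\nu)}$ decays faster than any power of $\jap{n}$. Let $(\zeta_0(\cdot-n))_n$ be a smooth partition of unity with $\zeta_0$ supported in $B(0,2)$. Then $\jap{v}^kh=\sum_n\jap{v}^k\zeta_0(\cdot-n)h_n$, and this series converges absolutely in $L^2(J,H^\nu)$.
\end{proof}

By \eqref{eq:HD} we have $\bG_1\leq CD$, and $D(f_t)$ is locally integrable. So Proposition~\ref{prop:coercive} with $\eps=1$ and Lemma~\ref{lem:sum} recover a form of the estimate of \cite{ADVW}:
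\begin{equation}\label{eq:ae}
\text{for almost every }t>0,\qquad\sqrt{f_t}\in H^\nu(\R^3)\quad\text{for all }\nu<s .
\end{equation}

The next proposition is the main step. It does not use \eqref{hyp:ISV}.

\begin{prop}\label{prop:gain}
Let $t_0\geq0$ and $a\in(a_*,1]$, and suppose that $\sqrt{f_{t_0}}\in H^a(\R^3)$. Then there is $\delta>0$ such that
\begin{equation}\label{eq:gain}
\jap{v}^k\sqrt f\in L^2\big([t_0,t_0+\delta],H^\nu(\R^3)\big)\qquad\text{for all }k\geq0\text{ and }\nu<a+s .
\end{equation}
In particular $f\in L^1([t_0,t_0+\delta],L^p(\R^3))$ for some $p>3/(3+\gamma)$.
\end{prop}

\begin{proof}
We work on $[t_0,t_0+1]$. We choose $a_*<a_1<a_2<\min(a,|\gamma|/2)$ and set $\nu_1=|\gamma|/2-a_1$. The condition $a_1>a_*$ means exactly that $\nu_1<s$. For dyadic $\eps$, let
\[
X_\eps(t):=1+\max_{\eta\geq\eps\text{ dyadic}}\eta^{-2a}\,\Psi_{\eta^2}(f_t).
\]
The maximum is over a finite set, so $X_\eps$ is finite and continuous by Theorem~\ref{thm:key}. By Lemma~\ref{lem:Psi}, $X_\eps(t_0)\leq X_0$ for some $X_0$ independent of $\eps$.

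\textit{Step 1: absorbing the remainder.} By \eqref{eq:dyadic} and Lemma~\ref{lem:Psi},
\[
\cN_{a_2,\eps}(h_n)\leq C\cN_{a_2,\eps}(h)\leq C\sum_{\eta\geq\eps\text{ dyadic}}\eta^{-2a_2}\big(\Psi_{\eta^2}+\eta^2\big)\leq CX_\eps .
\]
H\"older's inequality and \eqref{eq:tail} then give
\[
\cN_{a_1,\eps}(h_n)\leq\cN_{a_2,\eps}(h_n)^{a_1/a_2}\,\|h_n\|_{L^2}^{2(1-a_1/a_2)}\leq CX_\eps\jap{n}^{-9}.
\]
For any $L\geq1$, we split the frequencies at $\jap{\xi}=L$ and use Proposition~\ref{prop:coercive}:
\[
\|h_n\|^2_{\nu_1,\eps}\leq L^{-2(s-\nu_1)}\|h_n\|^2_{s,\eps}+L^4\eps^2\leq C\jap{n}^5\big(L^{-2(s-\nu_1)}\bG_{\eps^2}+L^4\eps^2\big).
\]
Since $\jap{n}^{-4}$ is summable on $\mathbb Z^3$, Lemmas~\ref{lem:remainder} and~\ref{lem:Psi} yield
\[
\bR_{\eps^2}\leq C\Psi_{\eps^2}+CX_\eps\big(L^{-2(s-\nu_1)}\bG_{\eps^2}+L^4\eps^2\big).
\]
We take $L^{2(s-\nu_1)}$ to be a large multiple of $X_\eps$, and insert the result in \eqref{eq:key}. Both $\Psi_{\eps^2}$ and $\eps^2$ are at most $X_\eps\eps^{2a}$. So, with $N=1+2/(s-\nu_1)$, we obtain for almost every $t$
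\begin{equation}\label{eq:closed}
\frac{d}{dt}\Psi_{\eps^2}(f_t)+c\,\bG_{\eps^2}(f_t)\leq C_3\,X_\eps(t)^N\,\eps^{2a}.
\end{equation}

\textit{Step 2: a bound uniform in $\eps$.} We apply \eqref{eq:closed} at each dyadic scale $\eta\geq\eps$. Since $X_\eta\leq X_\eps$, we get
\[
X_\eps(t)\leq X_0+C_3\int_{t_0}^tX_\eps(t')^Ndt'.
\]
By continuity, $X_\eps\leq X_0+1$ on $[t_0,t_0+\delta]$, where $\delta=\min\big(1,C_3^{-1}(X_0+1)^{-N}\big)$ does not depend on $\eps$.

\textit{Step 3: using the dissipation.} We integrate \eqref{eq:closed} over this interval and use $\Psi_{\eps^2}\geq0$. With Proposition~\ref{prop:coercive}, this gives for all dyadic $\eps$
\[
\int_{t_0}^{t_0+\delta}\|h_n\|^2_{s,\eps}\,dt\leq C\jap{n}^5\eps^{2a}.
\]
Let $0<a'<a$. We multiply by $\eps^{-2a'}$ and sum over $\eps$. By \eqref{eq:dyadic},
\[
\int_{t_0}^{t_0+\delta}\|h_n\|^2_{H^{a'+s}}\,dt\leq C_{a'}\jap{n}^5,
\]
and Lemma~\ref{lem:sum} gives \eqref{eq:gain}.

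Finally $a+s>|\gamma|/2$, so we can pick $\nu$ with $|\gamma|/2<\nu<\min(a+s,\frac32)$. Sobolev's inequality gives $\|f\|_{L^p}\leq C\|h\|^2_{H^\nu}$ with $p=3/(3-2\nu)>3/(3+\gamma)$.
\end{proof}

\subsection{Identification with the smooth solution}

We use two results from the literature. Equation \eqref{eq:boltz} depends on $b$ only through $b(\cos\theta)+b(-\cos\theta)$. So \eqref{hyp:kernel} implies the assumptions on the angular singularity made in both.

\begin{theorem}[Fournier and Gu\'erin {\cite[Corollary 1.5]{FG}}]\label{thm:FG}
Assume \eqref{hyp:kernel} and let $p>3/(3+\gamma)$. Consider two solutions of \eqref{eq:weak} on $[t_0,t_1]$ which have bounded energy and belong to $L^1([t_0,t_1],L^p(\R^3))$. If they agree at time $t_0$, then they agree on $[t_0,t_1]$.
\end{theorem}

\begin{theorem}[Imbert, Silvestre and Villani {\cite[Theorems 1.2, 1.6 and 2.1]{ISV}}, using \cite{HST}]\label{thm:ISV}
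Assume \eqref{hyp:kernel} and \eqref{hyp:ISV}. Let $g_0$ be a probability density with $\jap{v}^kg_0\in L^\infty$ for all $k$. Then \eqref{eq:boltz} has a global classical solution $g$ starting from $g_0$, which is bounded and has bounded energy on bounded time intervals. It has all the properties listed in Theorem~\ref{thm:power}(2).
\end{theorem}

We say that $t_1$ is a \emph{good time} for $f$ if $\sqrt{f_{t_1}}\in H^1$ and $\jap{v}^kf_{t_1}\in L^\infty$ for all $k$.

\begin{lemma}\label{lem:good}
The following statements hold.
\begin{enumerate}
\item If $\sqrt{f_{t_0}}\in H^a$ for some $a>a_*$, then there are good times $t_1>t_0$ arbitrarily close to $t_0$.
\item Assume \eqref{hyp:ISV}, and let $t_1$ be a good time. Then $f$ coincides on $[t_1,\infty)$ with the solution $g$ of Theorem~\ref{thm:ISV} that starts from $f_{t_1}$ at time $t_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Point (1).} We may assume that $a\leq1$. We apply Proposition~\ref{prop:gain} three times, recalling that $a>0$ and $s>\frac12$. The first application gives times arbitrarily close to $t_0$ at which $\sqrt f\in H^{\min(1,a+1/2)}$. Starting from such a time, the second one gives nearby times at which $\sqrt f\in H^1$. The third one gives nearby times at which $\jap{v}^k\sqrt f\in H^\nu$ for all $k$, with some $\nu>\frac32$. These are good times, since $H^\nu\subset L^\infty$.

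\textit{Point (2).} Let $T=\sup\{t\geq t_1:f=g\text{ on }[t_1,t]\}$, and suppose that $T<\infty$. By weak continuity $f_T=g_T$. This density has finite Fisher information: by assumption if $T=t_1$, and by Theorem~\ref{thm:ISV} otherwise. Proposition~\ref{prop:gain} with $a=1$ then shows that $f\in L^1([T,T+\delta],L^p)$ with $p>3/(3+\gamma)$. The same holds for $g$, which is bounded. By Lemma~\ref{lem:calculus}(3) and Theorem~\ref{thm:FG}, $f=g$ on $[T,T+\delta]$. This contradicts the definition of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of Theorem~\ref{thm:power}]
Point (1) was proved in Section~\ref{sec:H}.

The condition $\gamma+4s>0$ is equivalent to $s>a_*$. Under this condition, \eqref{eq:ae} shows that almost every $t_0>0$ satisfies the assumption of Lemma~\ref{lem:good}(1). So there are good times arbitrarily close to $0$, and Lemma~\ref{lem:good}(2) proves point (2).

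Now suppose that $\sqrt{f_0}\in H^a$ with $a>a_*$. Regularity follows in the same way, by taking $t_0=0$. Let $\tilde f$ be another H-solution starting from $f_0$. By Proposition~\ref{prop:gain}, both solutions belong to the class of Theorem~\ref{thm:FG} on some interval $[0,\delta]$, so they agree there. This interval contains a good time $t_1$, and after $t_1$ both solutions coincide with the same classical solution. This proves point (3). Theorem~\ref{thm:power} is the particular case \eqref{eq:power}.
\end{proof}

\appendix

\section{Manipulations of the weak formulation}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:calculus}]
We start with two classical estimates, see \cite{Vil98}. Let $\theta$ be the angle between $\sigma$ and $\sigma'$, and let $\mathsf B$ be the closed ball with diameter $[v,w]$. We have $\sqrt2\,\nabla_y\Phi=\nabla\varphi(v)-\nabla\varphi(w)$. Taylor's formula therefore gives
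\begin{equation}\label{eq:taylor}
|\Phi'-\Phi|\leq C\theta\min\Big(r\sup_{\mathsf B}|\nabla\varphi|,\ r^2\sup_{\mathsf B}|\nabla^2\varphi|\Big),\qquad
\big|\mathrm{Av}(\Phi'-\Phi)\big|\leq C\theta^2r^2\sup_{\mathsf B}|\nabla^2\varphi|,
\end{equation}
where $\mathrm{Av}$ is the average over $\sigma'$ at fixed $\theta$. Next, let $\Xi\geq0$ be symmetric in $\sigma$ and $\sigma'$. Factoring $F'-F$ as a difference of squares, we get
\begin{equation}\label{eq:CS}
\int r^\gamma\!\iint|F'-F|\,\Xi\,b\,d\sigma d\sigma'd\mu\leq C\,D(f)^{1/2}\Big(\int r^\gamma\!\iint F\,\Xi^2\,b\,d\sigma d\sigma'd\mu\Big)^{1/2}.
\end{equation}
Since $r^\gamma\min(r,r^2)^2\leq1+r^2$, dominated convergence extends \eqref{eq:Hform} to $\varphi\in C_b^2$.

\textit{Point (1).} This is due to Carlen, Carvalho and Lu \cite{CCL}. We give a short proof for our kernels. For $R\geq1$, let $\varphi(v)=\jap{v}^k\jap{v/R}^{-k}$ and $J(t)=\int\varphi f_t$. Uniformly in $R$, we have
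\[
|\nabla\varphi|+|\nabla^2\varphi|\leq C\varphi,\qquad\sup_{\mathsf B}\varphi\leq C\big(\varphi(v)+\varphi(w)\big).
\]
For $r\leq1$, all the values of $\varphi$ on $\mathsf B$ are comparable. So \eqref{eq:taylor} and \eqref{eq:CS} bound the contribution of this region to $\dot J$ by $CD(f_t)^{1/2}J$.

For $r\geq1$, we remove the angles $\theta<\eta$, exchange $\sigma$ and $\sigma'$ in the term containing $F'$, and let $\eta\to0$. This puts the contribution in the form \eqref{eq:weak}. Now
\[
|\mathrm{Av}(\Phi'-\Phi)|\leq C\min(1,r^2\theta^2)\big(\varphi(v)+\varphi(w)\big),\qquad r^\gamma\int\min(1,r^2\theta^2)\,b\,d\sigma'\leq Cr^{\gamma+2s}\leq C .
\]
Hence $\dot J\leq C(1+D(f_t)^{1/2})J$. We apply Gr\"onwall's lemma and let $R\to\infty$.

\textit{Point (2).} We use the test functions $\varphi_x=G_\tau(x-\cdot)$, with corresponding $\Phi_x$. For all $v\in\R^3$ we have $\int\jap{x}^2(|\nabla G_\tau|+|\nabla^2G_\tau|)(x-v)\,dx\leq C_\tau\jap{v}^2$. The integral form of Taylor's formula thus gives
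\[
\Xi:=\int_{\R^3}\jap{x}^2|\Phi_x'-\Phi_x|\,dx\leq C_\tau\,\theta\min(r,r^2)\big(\jap{v}^2+\jap{w}^2\big).
\]
For this $\Xi$, the right-hand side of \eqref{eq:CS} is at most $C_\tau D(f)^{1/2}m_6(f)^{1/2}$. Moreover $|\log P_\tau f(x)|\leq C\jap{x}^2$, with $C$ depending only on $\tau$ and $m_2(f)$. This proves the absolute convergence of \eqref{def:Dtau} and the local integrability of $D_\tau(f_t)$.

By \eqref{eq:Hform}, for each $x$ the positive function $t\mapsto P_\tau f_t(x)$ is locally absolutely continuous, and
\[
\frac{d}{dt}\big(P_\tau f_t\log P_\tau f_t-P_\tau f_t\big)(x)=-\frac12\log P_\tau f_t(x)\int r^\gamma\,\cE(F_t,\Phi_x)\,d\mu .
\]
We integrate in $t$ and $x$. The bounds above justify the use of Fubini's theorem, and the formula follows.

\textit{Point (3).} By point (1), the formulation \eqref{eq:Hform} extends to functions with bounded second derivatives. By H\"older's inequality, $\iint r^{\gamma+2}F_t\,dvdw$ is integrable on $[t_0,t_1]$. We restrict \eqref{eq:Hform} to $\{\theta>\eta,\ r>\eta\}$ and exchange $\sigma$ and $\sigma'$ as above. We then let $\eta\to0$, using \eqref{eq:CS} on one side and the second bound in \eqref{eq:taylor} on the other.
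\end{proof}

\end{document}
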